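\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\s{\sigma}
\def\b{\beta}
\def\e{\varepsilon}
\def\La{\Lambda}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{{\rm Av}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\qed}{\hfill\ensuremath{\Box}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\begin{center}
{\sc\Large the ghirlanda-guerra identities at every temperature and ultrametricity in finite dimensions}\\
\vspace{.5cm}
{Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}\noindent
Every thermodynamically stable Gaussian spin glass obeys the Ghirlanda-Guerra
identities at every temperature, with an error of the optimal order
$|\La|^{-1/2}$. On $\Z^d$, if all pairs of spins interact, however weakly, the
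window overlaps obey the identities in distribution and are ultrametric,
without any perturbation. For non-summable power laws the same is true of the
overlap of the whole volume.
\end{abstract}

\section{Introduction}

The Ghirlanda-Guerra identities \cite{G,GG} and stochastic stability \cite{AC}
are the main general constraints known on the equilibrium state of a spin
glass. Contucci and Giardin\`a \cite{CG} proved the identities for the
normalized covariance of any centered Gaussian Hamiltonian whose variance is at
most proportional to the volume. Their result holds after integration over an
interval of temperatures, and they asked whether it holds at each temperature.
Later work \cite{Cha,P1,AuC} removed the integration wherever the limiting free
energy is differentiable. Through the Parisi formula this settles the question
for mixed $p$-spin models. For a lattice model such as the Edwards-Anderson
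model it leaves a countable set of possible exceptions, at which a first order
transition might occur.

A stronger form of the identities, in which the overlap is replaced by an
arbitrary function of it, implies ultrametricity \cite{P2}. It is usually
obtained by perturbing the Hamiltonian and averaging over parameters \cite{P3},
as was done in finite dimensions in \cite{CMS}. Without perturbation it is known
for generic mixed $p$-spin models \cite{P1} and, by the recent work of Aronow
and Lopatto \cite{AL}, for mixed even $p$-spin models. For unperturbed lattice
models the closest results that we know concern the stochastic stability of
metastates \cite{AD,R}; the paper \cite{R} also studies their ultrametricity
under further hypotheses.

Here we first answer the question of \cite{CG} for the whole class of models,
by a bound valid in every finite volume. The reason is that the law of the
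disorder, conditioned on any number of replicas, is strongly log-concave. With
gauge symmetry \cite{N} and the Brascamp-Lieb inequality \cite{BL}, this bounds
the variance of the energy by the volume. (Convexity in the disorder was used
for a different purpose, the study of negative moments, in \cite{Che}.)

We then turn to the stronger form. It is false in the generality of \cite{CG},
but we prove it for all Gaussian lattice models in which every pair of spins
interacts. In such a model a rare local arrangement of the couplings imitates
the usual perturbation, while no local arrangement can affect the law of the
overlaps. The first of these facts adapts a construction from the theory of
Boltzmann machines \cite{LB}. The second is a form of the ergodicity argument
of \cite{NS,AD}.

Sec.~2 contains the definitions, Sec.~3 the results and Sec.~4 the proofs.
Sec.~5 says what remains open.

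\section{Definitions}

Let $\La$ be a finite set, $\s\in\{-1,1\}^\La$ and $\s_X=\prod_{x\in X}\s_x$.
The inverse temperature is $\b>0$.

\begin{enumerate}
\item {\it Gaussian Hamiltonian}.
\begin{equation}\label{ham}
H_\La(\s)=-\sum_{\emptyset\ne X\subset\La}J_X\s_X ,
\end{equation}
where the $J_X$ are independent centered Gaussian variables with variances
$\Delta_X^2\ge0$, which may depend on $\La$. The average over the disorder is
$\Av$. The {\it variance} of the Hamiltonian is $\sum_X\Delta_X^2$.

\item {\it Thermodynamic stability}. The normalized covariance is
\[
c(\s,\tau)=\frac1{|\La|}\sum_X\Delta_X^2\s_X\tau_X .
\]
As in \cite{CG}, a model is thermodynamically stable if $c(\s,\s)\le\bar c$ for
all $\La$.

\item {\it Quenched state}. Let ${\cal Z}=\sum_\s e^{-\b H_\La(\s)}$ and
$A=\Av\ln{\cal Z}$. Let $\Omega$ be the product Gibbs state of the replicas
$\s^1,\s^2,\dots$, and $\<-\>=\Av\,\Omega(-)$. We regard $\<-\>$ as a joint law
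of couplings and replicas, to which $\Var$ and ${\rm Cov}$ refer.

\item {\it Kernels}. A kernel is a function $q(\s,\tau)=\sum_Xa_X\s_X\tau_X$.
We write $q_{kl}=q(\s^k,\s^l)$ and, with $0/0=0$,
\[
\|q\|^2=\sum_{X\ne\emptyset}\frac{a_X^2}{\Delta_X^2}\in[0,\infty].
\]
Thus $\|c\|^2\le\bar c/|\La|$. The {\it site overlap} on a set $U$ is the kernel
$r_U=|U|^{-1}\sum_{x\in U}\s_x\tau_x$.

\item {\it Defect}. For a function $G$ of $R\ge1$ replicas,
\[
\delta_R(G,q)=R\<G\,q_{1,R+1}\>-\<G\>\<q_{12}\>-\sum_{l=2}^R\<G\,q_{1l}\>.
\]

\item {\it Identities in distribution}. An {\it array} is a random positive
semidefinite matrix $(Q_{kl})_{k,l\ge1}$ with unit diagonal, whose law is
invariant under finite permutations of the indices. It satisfies the identities
in distribution if $\delta_R(G,Q^p)=0$ for all $R,p\ge1$ and all continuous
functions $G$ of $(Q_{kl})_{k,l\le R}$. We use two known facts.

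(F1) Such an array satisfies $Q_{12}\ge0$ (Talagrand's positivity principle) and
is {\it ultrametric}, that is $Q_{23}\ge\min(Q_{12},Q_{13})$, almost surely. Its
law is determined by that of $Q_{12}$, and is a limit of overlap laws of Ruelle
probability cascades. See \cite{P2} and \cite[Ch.~2]{P3}.

(F2) Let $Q,Q'$ be arrays whose joint law is permutation invariant, with
$\delta_R(G,Q^aQ'^{\,a'})=0$ for all $R\ge1$, $a,a'\ge0$ and all continuous $G$
depending on the first $R$ indices of both. Then $Q_{12}$ and $Q'_{12}$ are
almost surely nondecreasing functions of $Q_{12}+Q'_{12}$. This is Panchenko's
synchronization theorem \cite{P4}.

\item {\it Lattice models}. The variances are given for all finite
$X\subset\Z^d$, are translation invariant, and satisfy
$\sum_{X\ni0}\Delta_X^2<\infty$. Put $B_n=\{1,\dots,n\}^d$ and $\La=B_L$. The
Hamiltonian is $H_\La+V_L$, where the {\it boundary term} $V_L$ is any
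independent Gaussian Hamiltonian whose variances $v_X$ satisfy
$\sum_X|X|v_X=o(L^d)$. Free boundary conditions correspond to $V_L=0$. For pair
interactions, periodic ones are also of this form.

\item {\it Limit states and window overlaps}. Choose an origin $o$ uniformly in
$\La$, and translate all replicas by $-o$ (extending them by $+1$ outside the
box). A limit state $\mathbb P$, with expectation $\E$, is a weak limit of the
resulting laws along a subsequence $L\to\infty$. It is translation invariant.
The window overlap $Q^{[n]}$ is either $r_{B_n}^2$ or the link overlap
\[
\frac1{dn^d}\sum_{x\in B_n}\sum_{i=1}^d\s_x\s_{x+e_i}\tau_x\tau_{x+e_i}.
\]
By the ergodic theorem, $Q^{[n]}_{kl}$ converges in $L^1(\mathbb P)$ to the
entries $Q_{kl}$ of an array.
\end{enumerate}

\section{Results}

\begin{theorem}\label{t1}
For every Gaussian Hamiltonian, every $\b>0$, every kernel $q$ with
$\|q\|<\infty$ and every function $G$ of $R$ replicas,
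\begin{equation}\label{main}
|\delta_R(G,q)|\le\b^{-1}\|q\|\sqrt{\Var\,G}.
\end{equation}
In particular, for a thermodynamically stable model and $|G|\le1$,
\begin{align}
\Big|\Big\<G\Big(\sum_{k\ne l\le R}c_{kl}-2R\sum_{l\le R}c_{l,R+1}
+R(R+1)c_{R+1,R+2}\Big)\Big\>\Big|&\le\frac{2R}\b\sqrt{\frac{\bar c}{|\La|}},
\label{st1}\\
\Big|\sum_{k\le R}\<G\,c_{k,R+1}\>-(R+1)\<G\,c_{R+1,R+2}\>+\<G\>\<c_{12}\>\Big|
&\le\frac1\b\sqrt{\frac{\bar c}{|\La|}}.\label{st2}
\end{align}
The order $|\La|^{-1/2}$ of $\delta_R(G,c)$ cannot be improved.
\end{theorem}

\begin{remark}
The main theorem of \cite{CG} says that the integrals in $d\b^2$ of the two
expressions inside the absolute values tend to zero. Theorem \ref{t1} covers all
the examples given there, including the Edwards-Anderson model in any dimension,
and is uniform as $\b\to\infty$. It needs neither translation invariance nor the
existence of a thermodynamic limit.
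\end{remark}

The same method rules out first order transitions in the temperature.

\begin{theorem}\label{t2}
$A$ is a concave function of the vector $(\b^2\Delta_X^2)_X$. Consequently
$\<c_{12}\>$ is nondecreasing in $\b$, and for a thermodynamically stable model
$0\le A''(\b)\le\bar c|\La|$. Every limit of $A/|\La|$ has a $\bar c$-Lipschitz
derivative in $\b$.
\end{theorem}

For a general model the identities in distribution need a perturbation, and we
can say exactly how large it must be. Covariances are prescribed up to an
additive constant, which does not affect the Gibbs state.

\begin{theorem}\label{t3}
(i) Let $q$ be a kernel with $a_X\ge0$ and $\sum_Xa_X=1$. Add to $H_\La$ an
independent Gaussian Hamiltonian with covariance $s^2\sum_{p\ge1}2^{-p}q^p$. Then
$|\delta_R(G,q^p)|\le2^{p/2}/(\b s)$ whenever $|G|\le1$. Hence, if
$s=s_\La\to\infty$ arbitrarily slowly, every limit of $(q_{kl})$ satisfies the
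identities in distribution.

(ii) There are a thermodynamically stable model and a value of $\b$ such that no
limit of $(c_{kl})$ is ultrametric. This remains so if independent Gaussian
Hamiltonians of bounded variance are added to the model.
\end{theorem}

\begin{remark}
The standard form of (i) requires $s_\La\gg|\La|^{1/4}$ and an average over the
coefficients of the perturbation \cite[Ch.~3]{P3}. The example in (ii) is of a
known type \cite{BK}, and the effect of slowly growing perturbations on such an
example was studied in \cite{AK}.
\end{remark}

In finite dimensions the perturbation can be dispensed with.

\begin{theorem}\label{t4}
Consider a lattice model with $\Delta_{\{x,y\}}>0$ for all $x\ne y$, at any
$\b>0$. In every limit state the array $Q$ satisfies the identities in
distribution, and is therefore ultrametric. Its law depends neither on the
subsequence nor on the boundary terms.
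\end{theorem}

The model may have pair interactions only, and they may decay arbitrarily fast.
For the non-summable interactions of Khanin and Sinai \cite{KS} the window can
be replaced by the whole volume.

\begin{theorem}\label{t5}
Let $\Delta^2_{\{x,y\}}=|x-y|^{-2d\alpha}$ with $1/2<\alpha<1$, let all other
variances vanish, and let $V_L=0$. For every $\b>0$ the array
$(r_\La(\s^k,\s^l)^2)$ converges in law, as $L\to\infty$, to the array $Q$ that
Theorem \ref{t4} associates with the windows $r_{B_n}^2$. In particular the
absolute value of the site overlap is asymptotically ultrametric.
\end{theorem}

\section{Proof}

\subsection{Log-concavity Bounds, proof of Theorems \ref{t1} and \ref{t2}}

Write the Boltzmann weight as $\exp\sum_ib_ig_i\s_{X_i}$, with real $b_i$ and
independent standard Gaussians $g_i$. The same set may occur several times. Let
$\tilde g_i=g_i\s^1_{X_i}$. Lipschitz constants refer to the Euclidean norm.

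\begin{lemma}\label{lc}
For every Lipschitz function $F$:

(a) $\Var(F(g)\,|\,\s^1,\dots,\s^R)\le\Lip(F)^2$;

(b) $\s^1$ is uniform and independent of $\tilde g$, and
$\Var\,F(\tilde g)\le\Lip(F)^2$.
\end{lemma}
{\bf Proof.} The joint density of $g$ and $R$ replicas is proportional to
\begin{equation}\label{dens}
\exp\Big(-\frac{|g|^2}2+\sum_{l\le R}\sum_ib_ig_i\s^l_{X_i}-R\ln{\cal Z}(g)\Big).
\end{equation}
The function $\ln{\cal Z}$ is convex. So for fixed replicas the density has the
form $e^{-W}$ with ${\rm Hess}\,W\ge I$. For such a density the variance of $F$
is at most the mean of $|\nabla F|^2$, by the Brascamp-Lieb inequality \cite{BL}.
This proves (a).

For each configuration $\eta$, the function $\cal Z$ is invariant under the gauge
transformation $g_i\mapsto g_i\eta_{X_i}$. Hence (\ref{dens}) with $R=1$ is a
function of $\tilde g$ alone. This gives the first part of (b), and the second
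then follows from (a). \qed

\medskip\noindent
{\bf Proof of Theorem \ref{t1}.} Let
\begin{equation}\label{K}
K=\sum_{X:\,\Delta_X>0}\frac{a_X}{\Delta_X^2}J_X\s^1_X .
\end{equation}
This is a linear function of $\tilde g$ with Lipschitz constant $\|q\|$, so
$\Var\,K\le\|q\|^2$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\<KG\>=\b\Big\<G\Big(\sum_{l\le R}q_{1l}-Rq_{1,R+1}\Big)\Big\>,\qquad
\<K\>=\b(q_{11}-\<q_{12}\>).
\end{equation}
Since $q_{11}$ is a constant, ${\rm Cov}(K,G)=-\b\,\delta_R(G,q)$. The Schwarz
inequality gives (\ref{main}).

Let $\delta_R^{(l)}$ be the defect $\delta_R(G,c)$ with replica $l$ in the role of
replica $1$. The expressions in (\ref{st1}) and (\ref{st2}) are
$R\delta_{R+1}^{(R+1)}-\sum_{l\le R}\delta_R^{(l)}$ and $-\delta_{R+1}^{(R+1)}$.
Both bounds follow.

For optimality take $H_\La=-\sum_xJ_x\s_x$ with unit variances, and
$G=\tanh(\sqrt{|\La|}(c_{12}-\<c_{12}\>))$. The pairs
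$(J_x\s_x^1,\s_x^1\s_x^2)$ are independent and identically distributed, with
covariance $\Av(J\tanh\b J)\,(1-\Av\tanh^2\b J)>0$. By the central limit theorem
$\sqrt{|\La|}\,{\rm Cov}(K,G)$ has a positive limit. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{t2}.} By continuity it is enough to consider a segment
along which every $b_X^2=\b^2\Delta_X^2$ is positive and affine. Dots denote
derivatives along it, so that $b_X\ddot b_X=-\dot b_X^2$. Put
$T=\sum_X\dot b_Xg_X(\s^1_X-\s^2_X)$. Differentiating twice and integrating by
parts,
\[
\ddot A=\frac12\<T^2\>+\sum_X\ddot b_X\<g_X\s^1_X\>
=\frac12\<T^2\>-\sum_X\dot b_X^2\<1-\s^1_X\s^2_X\>.
\]
Given $\s^1$ and $\s^2$, the gauge transformation with $\eta=\s^1\s^2$ preserves
(\ref{dens}) for $R=2$ and changes the sign of $T$. So $T$ has conditional mean
zero, and Lemma \ref{lc}(a) gives
\[
\<T^2\>\le\sum_X\dot b_X^2\<(\s^1_X-\s^2_X)^2\>=2\sum_X\dot b_X^2\<1-\s^1_X\s^2_X\>.
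\]
Hence $\ddot A\le0$. In particular $A'(\b)/\b=|\La|(c_{11}-\<c_{12}\>)$ is
nonincreasing. As $A$ is convex in $\b$ and $\<c_{12}\>\ge0$, we get
$0\le A''\le A'/\b\le\bar c|\La|$. The convexity of $A/|\La|$ and of
$\bar c\b^2/2-A/|\La|$ passes to limits and gives the last assertion. \qed

\subsection{Perturbation Bounds, proof of Theorem \ref{t3}}

In the next two lemmas $V$ is a Gaussian Hamiltonian of variance $v$, independent
of $H$.

\begin{lemma}\label{stab}
Let $H$ be a Gaussian Hamiltonian, $F$ a Lipschitz function of its variables
$\tilde g$, and $q$ a kernel whose norm is computed with the variances of $H$.
Then
\[
|\<F\>_{H+V}-\<F\>_H|\le2\b\sqrt v\,\Lip(F),\qquad
|\<q_{12}\>_{H+V}-\<q_{12}\>_H|\le2\sqrt v\,\|q\|.
\]
\end{lemma}
{\bf Proof.} In the state of $H+tV$ we have
\[
\frac d{dt}\<F\>=\b\,{\rm Cov}\big(F,V(\s^2)-V(\s^1)\big).
\]
By Lemma \ref{lc}(b), $\Var\,F\le\Lip(F)^2$ and $\Var\,V(\s^l)\le v$. This gives
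the first bound. For the second take $F=K$ from (\ref{K}); the formula
(\ref{ibp}) for $\<K\>$ holds for every $t$. \qed

\begin{lemma}\label{jen}
Let $H$ be any random Hamiltonian, and $f\ge0$, $|F|\le1$ functions of $R$
replicas. Then
\[
\<f\>_{H+V}\ge e^{-R\b^2v/2}\<f\>_H,\qquad|\<F\>_{H+V}-\<F\>_H|\le R\b^2v .
\]
\end{lemma}
{\bf Proof.} Fix $H$, with Gibbs state $\Omega$, and assume $f\not\equiv0$. Then
\[
\ln\Omega_{H+V}(f)=\ln\Omega\big(fe^{-\b\sum_lV(\s^l)}\big)-R\ln\Omega(e^{-\b V}).
\]
Average over $V$. By Jensen's inequality the first logarithm has mean at least
$\ln\Omega(f)$, and the second has mean at most $\b^2v/2$. One more use of
Jensen's inequality gives the first bound. Applying it to $f=1\pm F$ gives the
second. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{t3}.} (i) The coefficients $a_X^{(p)}$ of $q^p$ are
nonnegative and sum to one. The perturbed variances are at least
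$s^22^{-p}a_X^{(p)}$. So $\|q^p\|^2\le2^p/s^2$, and (\ref{main}) applies.

(ii) Let $\La=\{1,\dots,2N\}$. Put $\Delta_X^2=N2^{-N}$ if $X$ consists only of
odd sites or only of even sites, and $\Delta_X=0$ otherwise. This is a sum of two
independent random energy models, and $c=(q+q')/2-2^{-N}$. Here $q$ and $q'$ are
the indicators that two configurations agree on the odd and on the even sites.

For each of the two models $A/N\to\b\b_c$ when $\b\ge\b_c=\sqrt{2\ln2}$
\cite{D,OP}. Take $\b=2\b_c$. Since $A'=\b N(1-\<q_{12}\>)$, convexity gives
$\<q_{12}\>\to1/2$. By Theorem \ref{t1}, $\delta_2(q_{12},q)\to0$, and so
$\<q_{12}q_{13}\>\to3/8$. Therefore the event
\[
q_{12}=q'_{13}=1,\qquad q_{13}=q'_{12}=0
\]
has limiting probability $(1/8)^2$. On this event $c_{12}=c_{13}=c_{23}+1/2$. By
Lemma \ref{jen}, its probability stays bounded away from zero under perturbations
of bounded variance. \qed

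\subsection{Hidden Spins, proof of Theorem \ref{t4}}

We work along a subsequence that defines $\mathbb P$. Sites and couplings are
labeled relative to the origin $o$, and $\E_o$ is the average over $o$. A fixed
finite set lies in $\La$ for all but a vanishing fraction of origins, which we
ignore. For a quantity $a$ depending on $L$ and $o$, put
\[
\tn a=\limsup_{L\to\infty}\E_o|a| .
\]
Both window overlaps are averages of $\s_Y\tau_Y$ over a random set $Y$ with zero
or two elements. Taking the symmetric difference $X$ of $p$ independent copies of
$Y$, we get
\begin{equation}\label{rep}
(Q^{[n]})^p={\rm E}_X\,\s_X\tau_X,\qquad X\subset\{1,2,\dots\}^d,\quad
|X|\hbox{ even},\quad|X|\le2p .
\end{equation}

\begin{lemma}\label{gad}
Let $|X|$ be even, $u$ real and $\e>0$. There are $2^{|X|}$ linear forms
$\ell_z(\s)=\sum_{x\in X}b_{zx}\s_x$ such that $\sum_z\ln\cosh\ell_z$ is
uniformly within $\e$ of $u\s_X$ plus a constant.
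\end{lemma}
{\bf Proof.} We may assume $u\ne0$ and $X\ne\emptyset$. One form produces any
pair term, because
\[
\ln\cosh(a\s_x\pm a\s_y)=\tfrac12(1\pm\s_x\s_y)\ln\cosh2a .
\]
Fix $y\in X$, and define $b$ by $\ln(1+e^{2b})=2|u|$. For $\eta\in\{-1,1\}^X$
with $\eta_y=1$ let
\[
t_\eta=b+\lambda\sum_{x\in X\setminus\{y\}}(\eta_x\s_x\s_y-1).
\]
Then $\s_yt_\eta$ is a linear form, and as $\lambda\to\infty$
\[
\ln\big(2\cosh(\s_yt_\eta)\big)+t_\eta=\ln(1+e^{2t_\eta})\;\to\;
2|u|\,{\bf1}\{\s=\pm\eta\hbox{ on }X\}.
\]
Sum over the $2^{|X|-2}$ patterns with $u\eta_X>0$. Since $|X|$ is even, the limit
is $u\s_X+|u|$. The sum of the $t_\eta$ is a constant plus $|X|-1$ pair terms,
which take $|X|-1$ more forms. The remaining forms are set to zero. \qed

\medskip
Let $D$ be a finite set of sites with negative coordinates, which we call hidden.
Let $\phi=\sum_{i=1}^Mu_i\s_{X_i}$, where the $X_i\subset\{1,2,\dots\}^d$ have even
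cardinality and $\sum_i2^{|X_i|}\le|D|$. Define the state $\<-\>^\phi$ by deleting
from $H_\La+V_L$ all terms that meet $D$, and multiplying the Boltzmann weight by
$e^\phi$. The set $D$ is suppressed in the notation, and $\<-\>^0$ is the case
$\phi=0$.

The deleted terms of $V_L$ have a variance whose mean over $o$ tends to zero.
Those of $H_\La$ have variance at most $|D|\sum_{X\ni0}\Delta_X^2$. So Lemma
\ref{jen} gives a constant $C_D$, independent of $n$ and $n'$, with
\begin{equation}\label{cav}
\tn{\<|Q^{[n]}_{12}-Q^{[n']}_{12}|\>^0}\le C_D\,\E|Q^{[n]}_{12}-Q^{[n']}_{12}| .
\end{equation}

The next lemma realizes $\<-\>^\phi$ inside the original model.

\begin{lemma}\label{sim}
Given $D,\phi,R$ and $\e>0$, there is a bounded Lipschitz function $\chi$ of
finitely many couplings $J_X$, with $\Av\,\chi=1$, such that
\[
\tn{\<F\>^\phi-\<F\chi\>}\le\e
\]
for every $|F|\le1$ depending on finitely many spins outside $D$ in $R$ replicas.
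The function $\chi$ depends neither on the subsequence nor on $V_L$.
\end{lemma}
{\bf Proof.} Apply Lemma \ref{gad} to each term of $\phi$, and assign each linear
form to its own site $z\in D$. Let ${\cal X}_k$ be the family of sets with
$\Delta_X>0$ that meet $D$ and have diameter at most $k$. By the hypothesis of
Theorem \ref{t4}, for large $k$ it contains all pairs $\{z,x\}$ with $z\in D$ and
$x\in\bigcup_iX_i$. Fix the couplings in ${\cal X}_k$ at the values
$j_{\{z,x\}}=b_{zx}/\b$ on these pairs (zero if no coefficient was assigned), and
$j_X=0$ otherwise.

The other terms that meet $D$ form an independent Gaussian Hamiltonian, whose
variance $v$ satisfies
$\tn v\le|D|\sum_{X\ni0,\,{\rm diam}X>k}\Delta_X^2$. By Lemma \ref{jen}, for large
$k$ they can be deleted at a cost of at most $\e/3$.

The sum over the hidden spins now produces the weight $\prod_z2\cosh\ell_z$. Up to
a constant factor, its ratio to $e^\phi$ is as close to one as we wish. Replacing
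it by $e^\phi$ thus costs at most $\e/3$.

Finally, the conditional mean of $\Omega(F)$ given the couplings in ${\cal X}_k$
is $2\b R$-Lipschitz in each of them. These couplings have a positive density. So
it suffices to take $\chi\ge0$ supported in a small ball around $j$. \qed

\begin{lemma}\label{neu}
For every $D$, $\phi$ and every continuous function $F$ of finitely many overlaps,
\[
\lim_{n\to\infty}\tn{\<F(Q^{[n]})\>^\phi-\<F(Q^{[n]})\>}=0 .
\]
\end{lemma}
{\bf Proof.} By Lemma \ref{sim} it suffices to show that
$h_n=\tn{\<F(Q^{[n]})(\chi-1)\>}$ tends to zero for each fixed $\chi$. Let
$\chi_x$ be the translate of $\chi$ by $x$. Moving the origin by $x$ changes an
average over $o$ by $o(1)$, and changes $Q^{[n]}$ by $O(|x|/n)$. Since $F$ is
uniformly continuous, for fixed $k$ we obtain
\[
\limsup_nh_n\le\limsup_n\,\tn{\,k^{-d}\sum_{x\in B_k}|\<F(Q^{[n]})(\chi_x-1)\>|\,}.
\]
For suitable signs, which do not depend on the disorder, the quantity inside equals
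$\<F(Q^{[n]})\,k^{-d}\sum_x\pm(\chi_x-1)\>$. The variables $\chi_x-1$ are bounded
and centered, and each is independent of all but a bounded number of the others.
The Schwarz inequality gives the bound $Ck^{-d/2}$. Let $k\to\infty$. \qed

\medskip
We say that $a$ {\it has a universal limit} if $\tn{a-\bar a}=0$ for a number
$\bar a$ that depends neither on the subsequence nor on the boundary terms.

\begin{lemma}\label{loc}
(a) Let $f$ be a bounded Lipschitz function of finitely many couplings $J_X$ and
finitely many spins of one replica. Then $\<f\>$ has a universal limit.

(b) If $X\subset\{1,2,\dots\}^d$, $|X|$ is even and $2^{|X|}\le|D|$, then
$\<\s^1_X\s^2_X\>^0$ has a universal limit.
\end{lemma}
{\bf Proof.} (a) By Lemma \ref{lc}(b) we can average over the uniform $\s^1$. So we
may assume that $f$ is a bounded Lipschitz function of finitely many $\tilde g_X$.

Tile $\Z^d$ by translates of $B_k$, with an offset $z$. Let $H'$ consist of the
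terms of $H_\La$ that lie within one tile. The rest of $H_\La+V_L$ has variance at
most $(w_k+o(1))L^d$, where
\begin{equation}\label{cut}
w_k=k^{-d}\sum_{x\in B_k}\ \sum_{X\ni x,\ X\not\subset B_k}\Delta_X^2\;\to\;0
\qquad(k\to\infty).
\end{equation}
Write $f_o$ for $f$ placed at $o$. Call $o$ good if its tile is contained in $\La$
and contains all the sets on which $f_o$ depends. The fraction of other origins is
at most $C/k+o(1)$. For any choice of signs, $L^{-d}\sum_{o\ \rm good}\pm f_o$ has
Lipschitz constant at most $CL^{-d/2}$. Lemma \ref{stab}, applied to $H'$, yields
\[
\tn{\<f\>-\theta_k(o-z)}\le C\sqrt{w_k}+C/k .
\]
Here $\theta_k$ is the periodic function that gives the expectation of $f$ at each
position in an isolated tile, and is zero where $f$ does not fit. Averaging over
$z\in B_k$, we may replace $\theta_k$ by its mean $\bar\theta_k$. Hence
$\bar\theta_k$ is a Cauchy sequence, and its limit is the required number.

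(b) Let $X\ne\emptyset$. By (a) and Lemma \ref{sim}, $\<\s^1_X\>^{u\s_X}$ has a
universal limit for each $u$. Let $m=\Omega(\s^1_X)$ be computed in the system with
$\phi=0$. Then $\Av\,m=0$ by Lemma \ref{lc}(b), and
\[
\<\s^1_X\>^{u\s_X}=\Av\,\frac{m+\tanh u}{1+m\tanh u}
=u\big(1-\<\s^1_X\s^2_X\>^0\big)+O(u^2),
\]
uniformly in $L$ and $o$. Divide by $u$ and let $u\to0$. \qed

\begin{lemma}\label{mom}
The moments $\mu_p=\E\,Q_{12}^p$ depend neither on the subsequence nor on the
boundary terms, and
\[
\lim_{n\to\infty}\tn{\<(Q^{[n]}_{12})^p\>-\mu_p}=0 .
\]
\end{lemma}
{\bf Proof.} Take $|D|=4^p$. By (\ref{rep}) and Lemma \ref{loc}(b),
$\<(Q^{[n]}_{12})^p\>^0$ has a universal limit $\mu_{p,n}$. By (\ref{cav}) and
Lemma \ref{neu} with $\phi=0$,
\[
\limsup_{n'\to\infty}\tn{\<(Q^{[n']}_{12})^p\>-\mu_{p,n}}
\le pC_D\,\E|Q^{[n]}_{12}-Q_{12}| .
\]
The right side tends to zero with $n\to\infty$. Also
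$\E_o\<(Q^{[n']}_{12})^p\>\to\mu_p$ as $L\to\infty$ and then $n'\to\infty$. So
$\mu_{p,n}\to\mu_p$, and both claims follow. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{t4}.} Fix $p$, $R$ and a continuous $G$ with $|G|\le1$.
Take $s,\e>0$, integers $M,n$, and a hidden set with $|D|=M4^p$ that does not
depend on $n$. Let $X_1,\dots,X_M$ be independent copies of the random set in
(\ref{rep}). With new independent standard Gaussians $\xi=(\xi_1,\dots,\xi_M)$,
put
\[
\phi=\frac s{\sqrt M}\sum_{i=1}^M\xi_i\s_{X_i},\qquad
\kappa(\s,\tau)=\frac1M\sum_{i=1}^M\s_{X_i}\tau_{X_i}.
\]
Let $\<-\>^*$ be the average of $\<-\>^\phi$ over $\xi$, and $\delta_R^*$ its
defect. For fixed $o$ and fixed $X_i$, this is the quenched state of a Gaussian
Hamiltonian for which $\|\kappa\|\le\b/s$. By Theorem \ref{t1}, for every $n'$,
\begin{equation}\label{star}
\big|\delta_R^*\big(G(Q^{[n']}),(Q^{[n']})^p\big)\big|
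\le\frac1s+2R\,\<|\kappa_{12}-(Q^{[n']}_{12})^p|\>^* .
\end{equation}

We estimate the last term on average over the $X_i$. If $|\xi|^2\le4M$, then
$|\phi|\le2s\sqrt M$. In that case the law of two replicas under $\<-\>^\phi$ has
density at most $e^{8s\sqrt M}$ with respect to their law under $\<-\>^0$. The
latter does not depend on the $X_i$. For fixed replicas, (\ref{rep}) and
Hoeffding's inequality show that $|\kappa_{12}-(Q^{[n]}_{12})^p|>\e$ with
probability at most $2e^{-M\e^2/2}$. Using also (\ref{cav}), we find
\begin{align*}
&\limsup_{n'\to\infty}\tn{{\rm E}_X\<|\kappa_{12}-(Q^{[n']}_{12})^p|\>^*}\;\le\;\rho,\\
&\rho=\e+2\,{\rm P}(|\xi|^2>4M)+4e^{8s\sqrt M-M\e^2/2}
+pC_De^{8s\sqrt M}\,\E|Q^{[n]}_{12}-Q_{12}| .
\end{align*}

Now average (\ref{star}) over $o$ and the $X_i$, and let $L\to\infty$ and then
$n'\to\infty$. By Lemma \ref{neu} and dominated convergence in $(X_i,\xi_i)$, we
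may replace $\<-\>^*$ by $\<-\>$ on the left side. By Lemma \ref{mom} we may then
replace the factor $\<(Q^{[n']}_{12})^p\>$ by the constant $\mu_p$. The defect has
become linear in the state, so its average over $o$ converges to the defect of $Q$
under $\mathbb P$. Thus, under $\mathbb P$,
\[
|\delta_R(G,Q^p)|\le1/s+2R\rho .
\]
Let $n\to\infty$, $M\to\infty$, $\e\to0$ and $s\to\infty$, in this order. This
proves the identities in distribution. The other assertions follow from (F1) and
Lemma \ref{mom}. \qed

\subsection{Synchronization of Blocks, proof of Theorem \ref{t5}}

Here $Q^{[n]}=r_{B_n}^2$. The moments $\mu_p$ are the same for all limit states, so
we may pass to subsequences freely. Let $\gamma=d(2\alpha-1)\in(0,d)$, and fix
$0<\gamma'<\min(\gamma,1)$. Choose $j_0\ge2$ and then $N>j_0$ such that
\begin{equation}\label{par}
(j+1)\gamma<(j-1)d\quad\hbox{for all }j\ge j_0,\qquad j_0\gamma<N\gamma'.
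\end{equation}
Put $b=\lfloor L^{1/N}\rfloor$. The cube $B_{b^N}$ fills a fraction $1-o(1)$ of
$\La$, and we ignore origins outside it. Let ${\cal U}_j$ be its partition into
cubes of side $b^j$, and
\[
S_j=\frac1{|{\cal U}_j|}\sum_{U\in{\cal U}_j}r_U^2 ,
\]
evaluated on the first two replicas. In $S_j$ a pair of sites in the same cube has
coefficient $2/(|{\cal U}_j|b^{2jd})$, and its variance is at least
$(\sqrt d\,b^j)^{-d-\gamma}$. Hence
\begin{equation}\label{nor}
\|S_j\|^2\le Cb^{j\gamma}L^{-d}.
\end{equation}

\begin{lemma}\label{blk}
Suppose that $\<S_j\>\to\mu_1$ for some $j\ge1$ and some boundary terms. Let
$U(o)\in{\cal U}_j$ be the cube containing the origin. Then
\[
\lim_{n\to\infty}\tn{\<(r_{B_n}-r_{U(o)})^2\>}=0,\qquad
\tn{\<r_{U(o)}^{2p}\>-\mu_p}=0\quad(p\ge1).
\]
\end{lemma}
{\bf Proof.} The average of the window $r_{B_n}$ over the origins in a cube $U$ is
$r_U+O(n/b^j)$. Therefore
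\[
\E_o\<(r_{B_n}-r_{U(o)})^2\>=\E_o\<r_{B_n}^2\>-\<S_j\>+o(1)\;\to\;
\E\,r_{B_n}^2-\mu_1 ,
\]
which tends to zero as $n\to\infty$. The second claim follows from the first and
Lemma \ref{mom}. \qed

\begin{lemma}\label{ind}
With $V_L=0$, we have $\<S_j\>\to\mu_1$ for $j_0\le j\le N$.
\end{lemma}
{\bf Proof.} We begin with $j=j_0$. Fix a limit state, defined by boxes $B_{L'}$
with free boundary conditions. For fixed $L$, tile $B_{L'}$ by copies of $B_L$. The
average of $S_{j_0}$ over the complete tiles has squared norm at most
$Cb^{j_0\gamma}L'^{-d}$. The couplings between tiles have total variance at most
$(w_L+o(1))L'^d$, where by (\ref{cut})
\[
w_L\le\sum_{x\ne0}|x|^{-d-\gamma}\min(1,d|x|/L)\le CL^{-\gamma'}.
\]
Apply Lemma \ref{stab}, average over the offset of the tiling, and let
$L'\to\infty$. This gives
\[
\big|\<S_{j_0}\>-\E\,r^2_{B_{b^{j_0}}}\big|\le C(b^{j_0\gamma}L^{-\gamma'})^{1/2}.
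\]
As $L\to\infty$ the right side tends to zero by (\ref{par}), and
$\E\,r^2_{B_{b^{j_0}}}\to\mu_1$.

Suppose now that the claim holds for some $j<N$. Call two cubes of ${\cal U}_j$
siblings if they lie in the same cube of ${\cal U}_{j+1}$. Put $s=\ln L$. For each
pair of distinct siblings $U,U'$, add an independent Gaussian Hamiltonian with
covariance
\[
s^2\sum_{a,a'\ge0}2^{-a-a'}r_U^a\,r_{U'}^{a'} .
\]
There are at most $L^db^{-(j-1)d}$ such pairs. The sum $V_L$ of these Hamiltonians
therefore satisfies $\sum_X|X|v_X\le Cs^2L^db^{-(j-1)d}$, and is a boundary term.
By Lemma \ref{stab}, (\ref{nor}) and (\ref{par}), it changes $\<S_j\>$ and
$\<S_{j+1}\>$ by at most
\[
Cs\,b^{((j+1)\gamma-(j-1)d)/2}\to0 .
\]
So it is enough to prove $\<S_j-S_{j+1}\>\to0$ in the perturbed model, to which
Lemma \ref{blk} applies at level $j$.

The quantity $2\<S_j-S_{j+1}\>$ is the average of $\<(r_U-r_{U'})^2\>$ over ordered
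pairs of siblings, equal ones included. Suppose it stays bounded away from zero
along a subsequence. By Lemma \ref{blk} we can then choose siblings $U,U'$ for
which $\<(r_U-r_{U'})^2\>$ is bounded away from zero, while $\<r_U^{2p}\>$ and
$\<r_{U'}^{2p}\>$ tend to $\mu_p$ for every $p$. Let $(r,r')$ be a joint limit of
the two overlap arrays.

As in Theorem \ref{t3}(i), $\|r_U^ar_{U'}^{a'}\|\le2^{(a+a')/2}/s\to0$. By Theorem
\ref{t1}, (F1) applies to $r$ and to $r'$, and (F2) applies to the pair. Thus
$r_{12}$ and $r'_{12}$ are nonnegative and have the same even moments, hence the
same law. They are also nondecreasing functions of one random variable. So they are
equal almost surely, a contradiction. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{t5}.} The partition ${\cal U}_N$ has a single cube, whose
overlap differs from $r_\La$ by $o(1)$. Lemmas \ref{ind} and \ref{blk} give
$\tn{\<(r_{B_n}-r_\La)^2\>}\to0$ as $n\to\infty$, for each pair of replicas. Hence
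every limit of the array $(r_\La(\s^k,\s^l)^2)$ has the law of $Q$, which is unique
by Theorem \ref{t4}. \qed

\section{Comments}

Theorems \ref{t1}, \ref{t2} and \ref{t3}(i) apply to the nearest neighbor
Edwards-Anderson model. Theorem \ref{t4} applies to it only after a tail of
infinite range has been added, however small and rapidly decaying. We have not been
able to remove this tail. With finite range, the hidden spins would have to be
joined to the window by chains of length of order $n$, and the constant $C_D$ in
(\ref{cav}) would no longer be independent of $n$.

Theorems \ref{t4} and \ref{t5} reduce the joint law of all the overlaps to the law
of $Q_{12}$. They do not decide whether that law is a point mass, that is, whether
replica symmetry is broken in finite dimensions.

\end{document}
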